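\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{tikz}
\tikzset{int/.style={circle,draw,fill,inner sep=0,minimum size=4}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mM}{\mathcal{M}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\otr}{otr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Trivalent graph cohomology and the rational homotopy groups of $\Diff(S^4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Graph Cohomology, Weight Systems, Diffeomorphism Groups}

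\begin{abstract}
We show that the even Kontsevich graph complex has non-zero cohomology in its top degree for every loop order $4j+2$ with $j\geq 1$. By a theorem of Watanabe it follows that $\pi_{4j}\Diff(S^4)\otimes\Q\neq 0$ for all $j\geq 1$. The classes are detected by a weight system that is defined after making one vertex of the graph external.
\end{abstract}
\maketitle

\section{Introduction}
Let $\GC$ be M. Kontsevich's even graph complex, in which a graph is oriented by an ordering of its edges. Let $\mA_k$ be the space spanned by the connected trivalent graphs with $2k$ vertices, oriented in this way, modulo the IHX relation. It is the top degree cohomology of $\GC$ in loop order $k+1$. T. Watanabe \cite[Theorem 1.1]{Wa1}, \cite[Theorem 1.1]{Wa2} proved that
\begin{equation}\label{equ:watanabe}
 \dim \pi_{(d-3)k}\bigl(B\Diff(D^d,\partial)\bigr)\otimes\Q \geq \dim \mA_k
\end{equation}
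for all even $d\geq 4$ and all $k\geq 1$. Since $\mA_2$ is spanned by the tetrahedron and is not zero, this disproved the Smale conjecture in dimension four. The same spaces occur in the cohomology of the moduli spaces of curves. By the work of M. Chan, S. Galatius and S. Payne \cite[Theorems 1.2 and 1.3]{CGP} one has
\begin{equation}\label{equ:cgp}
 \gr^W_{6g-6}H^{3g-3}(\mM_g;\Q)\cong \mA_{g-1}^*.
\end{equation}

Little is known about $\mA_k$. Computer calculations \cite{BNM,KWZ} give the following dimensions.
\[
\begin{array}{c|ccccccccc}
k&1&2&3&4&5&6&7&8&9\\ \hline
\dim\mA_k&0&1&0&0&1&0&0&0&1
\end{array}
\]
The lowest degree cohomology of $\GC$ is the Grothendieck-Teichm\"uller Lie algebra \cite{grt}, and the total cohomology grows super-exponentially with the loop order \cite{Bo}. Neither result produces classes in the top degree beyond the tetrahedron. To our knowledge it has been open whether $\mA_k\neq 0$ for infinitely many $k$, and whether $\Diff(S^4)$ has infinitely many non-trivial rational homotopy groups. We answer both questions affirmatively.

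\begin{thm}\label{thm:cor}
Let $j\geq 1$.
\begin{enumerate}
\item The group $\pi_{4j}\Diff(S^4)\otimes\Q$ is non-zero. More generally, $\pi_{(d-3)(4j+1)}(B\Diff(D^d,\partial))\otimes\Q\neq0$ for every even $d\geq 4$.
\item For $g=4j+2$ the middle cohomology $H^{3g-3}(\mM_g;\Q)$ is non-zero in the top weight $6g-6$.
\end{enumerate}
\end{thm}

The graphs responsible for these classes are easy to describe. Take two $k$-gons, and join the vertices of the first to those of the second by $k$ edges according to a permutation. Let $T_k$ be the sum of these graphs over all permutations, with the orientations specified in section \ref{sec:cocycles}.

\begin{thm}\label{thm:main}
Let $k\geq 5$ and $k\equiv 1 \bmod 4$. There is a linear function $w\colon\mA_k\to\Q$ such that
\[
 w(T_k)=\pm\, 8k\cdot k!.
\]
In particular $\mA_k\neq 0$.
\end{thm}

Theorem \ref{thm:cor} follows from Theorem \ref{thm:main} by \eqref{equ:watanabe}, \eqref{equ:cgp} and the standard equivalence $\Diff(S^4)\simeq O(5)\times\Diff(D^4,\partial)$. The proof of Theorem \ref{thm:main} is self-contained. We do not determine the dimension of $\mA_k$, and we say nothing about the other residues of $k$ modulo $4$.

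For the odd graph complex one constructs linear functions on trivalent graphs from Lie algebras with an invariant scalar product \cite{BN}. For the even complex the scalar product has to be odd. The basic example is the queer matrix algebra with its odd trace $\otr$, which was brought to graph complexes by S. Barannikov \cite{Ba1,Ba2}. It assigns zero to every closed trivalent graph, because $\otr(1)=0$. We change the construction in two ways. First, we treat $\otr(1)$ as an odd indeterminate. Second, we make one vertex of the graph external, and obtain a cubic polynomial in place of a number. The function $w$ is one of its coefficients.

It then has to be shown that the choice of the external vertex does not matter. Our argument for this resembles a construction in T. Willwacher's paper \cite{forms} on the action of the graph complex on differential forms. There, edges are detached from a distinguished vertex and reconnected to the remaining vertices in all possible ways. This is a graphical integration by parts, and the error term it produces is a tadpole. We reconnect one edge at a time, which moves the external vertex to a neighbor. For the odd complex, a similar passage from closed graphs to graphs with three legs is due to P. Vogel \cite{Vo}. Cutting a diagram open when its closed value vanishes is also familiar from the $\mathfrak{gl}(1|1)$ weight system \cite{FKV}.

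\subsection{Structure of the paper}
Section \ref{sec:complexes} introduces the graphs and an algebra of cyclic words in which we evaluate them. In section \ref{sec:proof} we construct $w$ and reduce Theorem \ref{thm:main} to a formula for its value on $T_k$. This formula is derived in section \ref{sec:explicit}.

\section{Graph complexes and cyclic words}\label{sec:complexes}

\subsection{The graph complex}
All graphs are finite and come with an ordering of their edges. We identify isomorphic graphs, and we identify two orderings up to the sign of the permutation relating them. A graph with two parallel edges is therefore zero. A \emph{tadpole} is an edge whose two ends lie at the same vertex.

The complex $\GC$ is spanned over $\Q$ by the connected graphs without tadpoles whose vertices are at least trivalent. The differential $\delta$ is the sum over all ways of splitting a vertex into two at least trivalent vertices, joined by a new edge. Each unordered partition of the half-edges is counted once, and the new edge comes first in the ordering.

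A trivalent vertex cannot be split, and a four-valent vertex can be split in three ways. The space $\mA_k$ is the quotient of the span of the trivalent graphs in $\GC$ with $2k$ vertices by the elements $\delta\Gamma$, where $\Gamma$ has one four-valent vertex and all its other vertices are trivalent.

\begin{rem}\label{rem:tadpole}
Suppose that a four-valent vertex carries a tadpole. One of its three splittings puts the tadpole on a trivalent vertex, and the other two produce parallel edges. So if tadpoles are allowed, the IHX relation sets every trivalent graph with a tadpole to zero. The space $\mA_k$ is thus the same in both conventions.
\end{rem}

\subsection{Some trivalent cocycles}\label{sec:cocycles}
Let $k\geq 3$ and $\pi\in S_k$. The graph $G_\pi$ consists of an inner polygon with vertices $u_1,\dots,u_k$, an outer polygon with vertices $v_1,\dots,v_k$, and spokes $s_1,\dots,s_k$, where $s_i$ joins $v_i$ to $u_{\pi(i)}$. The edges are ordered as
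\[
 u_1u_2,\dots,u_ku_1,\quad v_1v_2,\dots,v_kv_1,\quad s_1,\dots,s_k.
\]
For instance, the Petersen graph is of this form:
\[
\begin{tikzpicture}
\foreach \i in {1,...,5}{
 \node[int] (v\i) at (72*\i+18:1.2) {};
 \node[int] (u\i) at (72*\i+18:.6) {};
 \draw (v\i)--(u\i);}
\draw (v1)--(v2)--(v3)--(v4)--(v5)--(v1);
\draw (u1)--(u3)--(u5)--(u2)--(u4)--(u1);
\end{tikzpicture}
\]
We set
\[
 T_k=\sum_{\pi\in S_k}G_\pi .
\]
In other words, we insert the loop graph with $k$ vertices into the hub of the wheel with $k$ spokes, and keep the trivalent terms. The loop graphs with $4j+1$ vertices play a central role in \cite{KWZ}. The smallest of them is the tadpole, which defines the divergence operator of \cite{forms}.

\subsection{The algebra of cyclic words}
Fix an alphabet with infinitely many even and infinitely many odd letters, and write $|u|$ for the parity of a word $u$. Let $\W$ be the supercommutative $\Q$-algebra generated by symbols $[u]$ of parity $|u|+1$, one for each word $u$, subject to the relations
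\begin{equation}\label{equ:cyclic}
 [uv]=(-1)^{|u||v|}[vu].
\end{equation}
We extend $[\,\cdot\,]$ linearly to noncommutative polynomials. Square brackets always have this meaning, and commutators are denoted by $\ad$.

The empty word is allowed, and we write $p_0$ for its symbol. It is odd, so $p_0^2=0$. We also fix an even letter $x$ and put $p_r=[x^r]$. The elements $p_0,p_1,p_2,\dots$ generate an exterior algebra.

Let $h,h'$ be two different odd letters. On the monomials in which each of them occurs exactly once we define the \emph{contraction} $C_{hh'}$ by
\begin{align}
 C_{hh'}\bigl([hu][h'v]R\bigr)&=[uv]R, \label{equ:join}\\
 C_{hh'}\bigl([huh'v]R\bigr)&=2[u][v]R. \label{equ:cut}
\end{align}
Here $u,v$ are possibly empty words and $R$ is the product of the remaining symbols. Every such monomial can be brought into exactly one of these two forms, using \eqref{equ:cyclic} and supercommutativity. Exchanging the roles of $h$ and $h'$ multiplies both sides of \eqref{equ:join} by $(-1)^{|u||v|}$, and both sides of \eqref{equ:cut} by $(-1)^{(|u|+1)(|v|+1)}$. Hence $C_{hh'}=C_{h'h}$.

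The operator $C_{hh'}$ is odd, and it supercommutes with multiplication by elements not involving $h,h'$. It commutes with the algebra maps that erase an even letter, or that replace a letter other than $h,h'$ by another such letter of the same parity. Rules of this kind appear in \cite{Ba1}. What we need is that they remain consistent when $p_0$ is kept.

\begin{prop}\label{prop:anticommute}
Contractions along disjoint pairs of letters anticommute.
\end{prop}

We deduce this from a matrix model, which will be used again in section \ref{sec:explicit}.

\subsection{Matrices with an odd trace}
Let $\Lambda$ be a supercommutative $\C$-algebra. Adjoin an odd element $J$ that supercommutes with $\Lambda$ and satisfies $J^2=1$. We put
\[
 Q_n=\Mat_n(\Lambda)\oplus J\Mat_n(\Lambda),\qquad \otr(U+JV)=\tr V.
\]
If $u=U+JV$ is homogeneous, the entries of $U$ have parity $|u|$ and those of $V$ have parity $|u|+1$. For homogeneous $u=U+JV$ and $v=U'+JV'$ one has
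\begin{equation}\label{equ:otr}
 \otr(uv)=(-1)^{|u|}\tr(UV')+\tr(VU')=(-1)^{|u||v|}\otr(vu).
\end{equation}

Assign to each letter a generic element of $Q_n$ of the same parity. This means that $\Lambda$ is freely generated by all the matrix entries. By \eqref{equ:otr}, the rule $[u]\mapsto\otr(u)$ defines an algebra map $\ev_n\colon\W\to\Lambda$. Note that $\ev_n(p_0)=0$.

Write the elements assigned to two odd letters $h,h'$ as $c+Ja$ and $c'+Ja'$. The entries of $a,a'$ are even, and those of $c,c'$ are odd. Using left derivatives, define
\[
 D_{hh'}=-\sum_{i,j}\Bigl(\frac{\partial}{\partial a_{ij}}\frac{\partial}{\partial c'_{ji}}+\frac{\partial}{\partial c_{ij}}\frac{\partial}{\partial a'_{ji}}\Bigr).
\]

\begin{lemma}\label{lem:model}
We have $\ev_n\circ\, C_{hh'}=D_{hh'}\circ\ev_n$.
\end{lemma}
\begin{proof}
Let $u=U+JV$ and $v=U'+JV'$ be homogeneous and independent of $h,h'$. By \eqref{equ:otr},
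\begin{equation}\label{equ:pairing}
 \otr(hu)=\tr(aU)-\tr(cV).
\end{equation}
The operator $D_{hh'}$ only sees the terms containing $a$ and $c'$, or $c$ and $a'$. In $\otr(hu)\otr(h'v)$ these terms are
\[
 -\tr(aU)\tr(c'V')-\tr(cV)\tr(a'U').
\]
They are sent to $(-1)^{|u|}\tr(UV')+\tr(VU')=\otr(uv)$, in agreement with \eqref{equ:join}.

In $\otr(huh'v)$ the relevant terms are
\[
 \tr(aUc'U')-(-1)^{|u|}\tr(cUa'U')+(-1)^{|u|}\tr(aVc'V')-\tr(cVa'V').
\]
The first two are sent to $-(-1)^{|u|}\tr U\tr U'$ and $(-1)^{|u|}\tr U\tr U'$, which cancel. Each of the last two is sent to $\tr V\tr V'$. The sum is $2\otr(u)\otr(v)$, in agreement with \eqref{equ:cut}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:anticommute}]
Consider first the monomials that have no empty word and contain each of the letters $1,\dots,n$ exactly once. Up to sign they correspond to the permutations $\pi\in S_n$, the words being the cycles of $\pi$. We claim that their images under $\ev_n$ are linearly independent.

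Given $\pi$, substitute $t_lE_{l,\pi(l)}$ for the letter $l$, where $E_{ij}$ are the matrix units. Here $t_l=J\lambda_l$ for one letter in each cycle, and $t_l=\lambda_l$ for the other letters. Each $\lambda_l$ is either $1$ or a separate odd generator, chosen so that $t_l$ has the parity of $l$. The monomial of $\pi$ takes the value $\pm\prod_l\lambda_l\neq0$, and all other monomials vanish. This proves the claim.

Now let $C,C'$ be contractions along disjoint pairs of letters, and let $M$ be a monomial on which both are defined. Make the repeated letters of $M$ distinct. Insert a new even letter after each letter, and also into each empty word. Call the result $\tilde M$. The element
\[
 (CC'+C'C)\tilde M
\]
is a combination of monomials without repeated letters. They contain no empty word, since every contracted letter is followed by a new letter. The operators $D$ are odd and have constant coefficients, so they anticommute. By Lemma \ref{lem:model} our element is killed by all $\ev_n$, and by the claim it is zero. Erasing the new letters and restoring the old names gives $(CC'+C'C)M=0$.
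\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Graphs with an external vertex}
A \emph{marked graph} is a graph with one distinguished vertex, called external. The other vertices are called internal and are at least trivalent. Tadpoles are allowed in marked graphs. The operator $\delta$ acts on them by splitting internal vertices only. We write $(\Gamma,v)$ for a graph $\Gamma$ in which the vertex $v$ has been made external.

Let $\Gamma$ be a marked graph whose internal vertices are all trivalent. We regard its half-edges as odd letters. To an internal vertex $u$ with half-edges $h_1,h_2,h_3$ we assign
\[
 S_u=[h_1h_2h_3]+[h_1h_3h_2].
\]
By \eqref{equ:cyclic} this element is even and symmetric in the three letters. To a half-edge $h$ at the external vertex we assign the even element $[hx]$. For an edge $e$ let $C_e$ be the contraction of its two half-edges. If $e_1,\dots,e_N$ are the edges in their given order, we define
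\[
 Z(\Gamma)=C_{e_1}\cdots C_{e_N}\Bigl(\prod_{h\text{ external}}[hx]\prod_{u\text{ internal}}S_u\Bigr).
\]
This is a polynomial in $p_0,p_1,\dots$. By Proposition \ref{prop:anticommute} it changes by the sign of the permutation when the edges are reordered. So $Z$ is well defined on marked graphs, and it vanishes on graphs with parallel edges.

\begin{prop}\label{prop:IHX}
Let $\Gamma$ be a marked graph with one four-valent internal vertex, the other internal vertices being trivalent. Then $Z(\delta\Gamma)=0$.
\end{prop}
\begin{proof}
Let $h_1,\dots,h_4$ be the half-edges at the four-valent vertex. In each of the three terms of $\delta\Gamma$ we apply the contraction along the new edge first. This introduces the same sign in all three terms. By \eqref{equ:join}, the splitting $\{h_1,h_2\},\{h_3,h_4\}$ contributes the factor
\[
 [(h_1h_2+h_2h_1)(h_3h_4+h_4h_3)].
\]
The three factors add up to
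\[
 \frac12\sum_{\pi\in S_4}[h_{\pi(1)}h_{\pi(2)}h_{\pi(3)}h_{\pi(4)}].
\]
This sum is zero, because rotating a word of four odd letters by one step changes the sign of its symbol. The other factors and contractions are the same in the three terms.
\end{proof}

\begin{rem}
Polynomials in the entries of $a$ and $c$ are polyvector fields on the space of $n\times n$ matrices. Up to sign, $D_{hh'}$ is the operator attached to an edge in the usual action of graphs on polyvector fields. The element $S_u$ polarizes
\[
 \tfrac13\otr\bigl((c+Ja)^3\bigr)=\tfrac13\tr(a^3)+\tr(ac^2),
\]
which is the sum of a Casimir function and the linear Poisson structure of $\mathfrak{gl}_n$. Proposition \ref{prop:IHX} is its Maurer-Cartan equation.
\end{rem}

\subsection{Moving the external vertex}

\begin{prop}\label{prop:move}
Let $\Gamma\in\GC$ be a trivalent graph. Then $Z(\Gamma,v)$ does not depend on the vertex $v$.
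\end{prop}
\begin{proof}
We may assume that $\Gamma$ has no parallel edges. Since $\Gamma$ is connected, it suffices to compare the endpoints $v,v'$ of an edge $e$. We may take $e$ to be the first edge.

Contract $e$ and make the resulting four-valent vertex external. This gives a marked graph $\Gamma'$ without tadpoles. Number the half-edges at its external vertex so that $1,2$ come from $v$ and $3,4$ come from $v'$. For $i\neq l$ let $A_{il}=A_{li}$ be the marked graph obtained by moving the half-edges $i$ and $l$ to a new internal vertex, joined to the external vertex by a new first edge. Then
\[
 (\Gamma,v)=A_{34},\qquad (\Gamma,v')=A_{12}.
\]

Let $F_i$ be the sum of the graphs obtained from $\Gamma'$ by detaching the half-edge $i$ from the external vertex and reconnecting it to an internal vertex. Each summand has exactly one four-valent internal vertex. A splitting of this vertex pairs $i$ with one of the three other half-edges. Hence
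\[
 \delta F_i=\sum_f B_f,
\]
where $f$ runs over the half-edges at the internal vertices of $\Gamma'$. In $B_f$, the half-edges $i$ and $f$ lie at a new vertex, which is joined to the old vertex of $f$ by a new first edge. There are three cases.
\begin{itemize}
\item The half-edges $f$ and $f'$ form an edge between internal vertices. Then $B_f$ and $B_{f'}$ are the same graph, except that this edge and the new edge are interchanged. So $B_f+B_{f'}=0$.
\item The half-edge $f$ forms an edge with an external half-edge $l\neq i$. Then $B_f$ is $A_{il}$, with this edge and the new edge interchanged. So $B_f=-A_{il}$.
\item The half-edge $f$ forms an edge with $i$. Then the new vertex of $B_f$ carries a tadpole and is joined to an internal vertex. As in Remark \ref{rem:tadpole}, $B_f$ is one term of an IHX relation whose other two terms have parallel edges. So $Z(B_f)=0$ by Proposition \ref{prop:IHX}.
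\end{itemize}
Since $Z(\delta F_i)=0$, we obtain the four equations
\[
 \sum_{l\neq i}Z(A_{il})=0,\qquad i=1,2,3,4.
\]
Add the first two and subtract the last two. The result is $2Z(A_{12})-2Z(A_{34})=0$.
\end{proof}

\subsection{Conclusion of the proof}
For a trivalent graph $\Gamma\in\GC$ we define
\[
 w(\Gamma)=\text{the coefficient of $p_0p_1p_2$ in }Z(\Gamma,v),
\]
where $v$ is any vertex. Let $k\geq2$, and consider a relation $\delta\Gamma$ defining $\mA_k$. The graph $\Gamma$ has $2k-1$ vertices, so it has a trivalent vertex $v$. By Proposition \ref{prop:move} we may use this $v$ to evaluate all three terms of $\delta\Gamma$. Proposition \ref{prop:IHX} then shows that $w(\delta\Gamma)=0$. Thus $w$ is a linear function on $\mA_k$, and Theorem \ref{thm:main} is a consequence of the following formula.

\begin{prop}\label{prop:value}
For $k\geq5$ and $k\equiv1\bmod 4$ we have
\[
 Z(T_k,v_k)=\pm\,8k\cdot k!\;p_0p_1p_2.
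\]
\end{prop}

\section{The value on the graphs $T_k$}\label{sec:explicit}
This section proves Proposition \ref{prop:value}. We put $m=k-1$, so that $m$ is a positive multiple of $4$. We will perform the contractions in a convenient order, which is the same for all the graphs $G_\pi$. Signs written as $\pm$ depend only on $k$ and on the step of the computation.

\subsection{The inner polygon}
Let $\eta_i$ be the half-edge of the spoke $s_i$ on the inner polygon. We first contract the $k$ inner edges.

\begin{lemma}\label{lem:inner}
After these contractions and summation over $\pi\in S_k$, the product $S_{u_1}\cdots S_{u_k}$ becomes
\[
 \pm\,4k\,p_0\sum_{\rho\in S_m}[\eta_k\eta_{\rho(1)}\cdots\eta_{\rho(m)}].
\]
\end{lemma}
\begin{proof}
The sum over $\pi$ can be computed by using a single odd letter $\xi$ for all the $\eta_i$, and afterwards substituting $\eta_1,\dots,\eta_k$ for the $k$ occurrences of $\xi$ in all possible ways.

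Write $\ad z=\xi z-(-1)^{|z|}z\xi$. This is an odd derivation. Since $[\ad z]=0$, it satisfies
\[
 [(\ad z)z']=-(-1)^{|z|}[z\ad z'].
\]
Let $b_r$ and $b_r'$ be the half-edges at $u_r$ leading to $u_{r-1}$ and to $u_{r+1}$, respectively. Then
\[
 S_{u_r}=[b_r\ad b_r']=[b_r'\ad b_r].
\]
By \eqref{equ:join} and induction, contracting the edges $u_1u_2,\dots,u_{r-1}u_r$ turns $S_{u_1}\cdots S_{u_r}$ into $\pm[b_r'\ad^r b_1]$.

The operator $\ad^2$ is the commutator with $\xi^2$. Therefore
\[
 \ad^k b_1=\sum_{s=0}^{m/2}(-1)^s\binom{m/2}{s}\,\xi^{m-2s}(\xi b_1+b_1\xi)\,\xi^{2s}.
\]
By \eqref{equ:cut}, the last contraction sends $[b_k'\xi^\alpha b_1\xi^\beta]$ to $2[\xi^\alpha][\xi^\beta]$. Here $\alpha+\beta=k$ is odd, so one of the two exponents is even. But $[\xi^r]=0$ for even $r>0$, by \eqref{equ:cyclic}. Only the terms with $\beta=0$ or $\alpha=0$ remain. As $[\xi^k]$ is even, their sum is
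\[
 2\bigl(1+(-1)^{m/2}\bigr)p_0[\xi^k]=4p_0[\xi^k].
\]
Finally we substitute the $\eta_i$ and rotate $\eta_k$ to the front. Since $k$ is odd, the rotation produces no sign.
\end{proof}

\subsection{The outer polygon}
Let $h_1,h_2,h_3$ be the half-edges at the external vertex $v_k$ that belong to the edges $s_k$, $v_mv_k$ and $v_kv_1$, respectively. For the moment we give them the factors $[h_1x_1]$, $[h_2x_2]$, $[h_3x_3]$, with three different even letters $x_1,x_2,x_3$.

For an element $f\in\W$ that is linear in each of $\eta_1,\dots,\eta_m$, let $\lambda(f)$ be the result of contracting the spokes $s_1,\dots,s_m$ and the $k$ outer edges in
\[
 f\,[h_2x_2][h_3x_3]\,S_{v_1}\cdots S_{v_m}.
\]
The operator $\lambda$ is odd. In the expression of Lemma \ref{lem:inner}, contracting $s_k$ replaces $\eta_k$ by $x_1$. Hence
\begin{equation}\label{equ:reduction}
 Z(T_k,v_k)=\pm\,4k\,p_0\,\Phi(x,x,x),
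 \quad\text{where}\quad
 \Phi(x_1,x_2,x_3)=\lambda\Bigl(\sum_{\rho\in S_m}[x_1\eta_{\rho(1)}\cdots\eta_{\rho(m)}]\Bigr).
\end{equation}

Since $p_0^2=0$, we only need $\Phi$ modulo $p_0$. The element $\Phi$ is even, while the symbol of a word in even letters is odd. So every monomial of $\Phi$ has an even number of words, and
\begin{equation}\label{equ:alphas}
 \Phi\equiv\alpha_1[x_1][x_2x_3]+\alpha_2[x_2][x_1x_3]+\alpha_3[x_3][x_1x_2]\pmod{p_0}
\end{equation}
for some rational numbers $\alpha_i$. These numbers can be found by evaluating on matrices. To do so we use the following description of $\lambda$.

\begin{lemma}\label{lem:outer}
Let $y$ be an even letter and $\ad_yz=yz-zy$. Then
\[
 \lambda\bigl([\eta_1y]\cdots[\eta_my]\bigr)=\pm[x_2\ad_y^mx_3].
\]
\end{lemma}
\begin{proof}
Let $b,b'$ be the half-edges at $v_i$ leading to $v_{i-1}$ and to $v_{i+1}$, where $v_0=v_k$. Contracting the spoke $s_i$ turns $[\eta_iy]S_{v_i}$ into
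\[
 [y(bb'+b'b)]=-[b\ad_yb'].
\]
For an odd letter $h$ and an even noncommutative polynomial $z$, rule \eqref{equ:join} gives
\[
 C_{hb}\bigl(-[hz][b\ad_yb']\bigr)=-[z\ad_yb']=[b'\ad_yz].
\]
Start with $[h_3x_3]$ and go around the polygon. Each of the $m$ internal vertices applies $\ad_y$ once. The last contraction, with $[h_2x_2]$, gives the stated formula.
\end{proof}

\subsection{Evaluation on $2\times2$ matrices}
We now apply $\ev_2$, and regard $x_1,x_2,x_3,y$ as even elements of $Q_2$. Replacing each contraction $C$ by the operator $D$ defines $\lambda$ on all functions that are multilinear in the odd elements $\eta_1,\dots,\eta_m$ of $Q_2$. By Lemma \ref{lem:model} this is compatible with $\ev_2$.

Let $f(\xi)$ be a homogeneous polynomial of degree $m$ in the entries of an odd element $\xi\in Q_2$. We write $\lambda(f)$ for the value of $\lambda$ on the symmetric multilinear function whose restriction to the diagonal is $f$. In this notation, \eqref{equ:reduction} and Lemma \ref{lem:outer} read
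\begin{align}
 \ev_2\Phi&=m!\,\lambda\bigl(\otr(x_1\xi^m)\bigr),\label{equ:Phi}\\
 \lambda\bigl(\otr(\xi y)^m\bigr)&=\pm\,q(y),\qquad\text{where } q(y)=\otr(x_2\ad_y^mx_3).\label{equ:q}
\end{align}

Let $\sigma_0=1$ and let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. Write $\xi=c+Ja$ and $y=Y+J\Upsilon$. Expand $a=\sum_{\mu=0}^3a_\mu\sigma_\mu$, and likewise $c,Y,\Upsilon$. By \eqref{equ:pairing},
\[
 \otr(\xi y)=2\sum_{\mu=0}^3(a_\mu Y_\mu-c_\mu\Upsilon_\mu).
\]
Comparing coefficients in \eqref{equ:q} gives the following rule.
\begin{itemize}
\item[$(*)$] The operator $\lambda$ kills a monomial in the $a_\mu,c_\mu$ unless the corresponding monomial in the $Y_\mu,\Upsilon_\mu$ occurs in $q(y)$.
\end{itemize}

\begin{lemma}\label{lem:alphas}
We have $\alpha_1=\alpha_2=\alpha_3=\pm\frac23\,k!$.
\end{lemma}
\begin{proof}
If $x_3=1$, then $q=0$, and hence $\ev_2\Phi=0$ by $(*)$. Since $\otr(1)=0$, equation \eqref{equ:alphas} becomes
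\[
 (\alpha_1-\alpha_2)\otr(x_1)\otr(x_2)=0.
\]
Thus $\alpha_1=\alpha_2$. If $x_2=1$, then $q$ is the odd trace of a commutator, and again vanishes. This gives $\alpha_1=\alpha_3$.

To compute $\alpha_1$ we take
\[
 x_1=J\theta,\qquad x_2=X,\qquad x_3=J\Xi.
\]
Here $\theta$ is an odd scalar, and $X$ and $\Xi$ are generic traceless matrices with even and odd entries, respectively. Then $\otr(x_2)=\otr(x_3)=0$, so \eqref{equ:alphas} gives
\begin{equation}\label{equ:lhs}
 \ev_2\Phi=2\alpha_1\,\theta\tr(X\Xi).
\end{equation}
On the other hand $\otr(x_1\xi^m)=\theta f(\xi)$, where $f(\xi)$ is the trace of the component of $\xi^m$ in $\Mat_2(\Lambda)$. We claim that
\begin{equation}\label{equ:claim}
 \lambda(f)=2\lambda(|a|^m),\qquad\text{where } |a|^2=a_1^2+a_2^2+a_3^2.
\end{equation}

The odd scalar $c_0$ anticommutes with $\xi$, so $\xi^2$ does not involve $c_0$. As $m$ is even, neither does $f$. To apply $(*)$ we therefore only need $q(y)$ for $\Upsilon_0=0$. In that case, for any traceless matrix $V=\sum_{i=1}^3V_i\sigma_i$ with odd entries,
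\[
 \ad_y(JV)=J\ad_YV-\Upsilon V+V\Upsilon=J\ad_YV-2\sum_{i=1}^3\Upsilon_iV_i.
\]
The last term is an even scalar. It is killed by $\ad_y$, and its product with $X$ has odd trace zero. Consequently
\[
 q(y)=\tr(X\ad_Y^m\Xi)\qquad\text{for }\Upsilon_0=0.
\]
This polynomial involves only $Y_1,Y_2,Y_3$. By $(*)$ we may set $c=0$ and $a_0=0$ in $f$ without changing $\lambda(f)$. Then $\xi^2=a^2=|a|^2$ and $f=2|a|^m$, which proves \eqref{equ:claim}.

Now let $y=Y=\sum_{i=1}^3Y_i\sigma_i$ run over the real unit sphere $S^2$, equipped with its invariant probability measure $dY$. Since $m$ is even,
\[
 |a|^m=(m+1)\int_{S^2}\Bigl(\sum_{i=1}^3a_iY_i\Bigr)^m dY=\frac{m+1}{2^m}\int_{S^2}\otr(\xi Y)^m\,dY.
\]
On traceless matrices, $\ad_Y^m$ is $2^m$ times the orthogonal projection onto the plane perpendicular to $Y$. The average of this projection over $S^2$ is $\frac23$ times the identity. So \eqref{equ:q} yields
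\[
 \lambda(|a|^m)=\pm\tfrac23(m+1)\tr(X\Xi).
\]
Together with \eqref{equ:Phi} and \eqref{equ:claim} this shows that
\[
 \ev_2\Phi=\pm\tfrac43\,k!\;\theta\tr(X\Xi).
\]
The lemma follows by comparison with \eqref{equ:lhs}.
\end{proof}

By Lemma \ref{lem:alphas} and \eqref{equ:alphas} we have $\Phi(x,x,x)\equiv\pm2\,k!\,p_1p_2$ modulo $p_0$. Substituting into \eqref{equ:reduction} proves Proposition \ref{prop:value}, and with it Theorems \ref{thm:main} and \ref{thm:cor}. \qed

\begin{rem}
The maps $\ev_n$ kill the monomial $p_0p_1p_2$, so $w$ cannot be read off from the evaluation of a graph on matrices. The computation above is possible because the inner polygon of $T_k$ supplies the factor $p_0$ by itself. This step is also the only place where we use that $k\equiv1\bmod4$, rather than just that $k$ is odd.
\end{rem}

\end{document}
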